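\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1in]{geometry}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\numberwithin{equation}{section}
\newcommand{\R}{\mathbb{R}}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cX}{\mathcal{X}}
\newcommand{\cU}{\mathcal{U}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\ord}{ord}
\DeclareMathOperator{\diag}{diag}
\DeclareMathOperator{\dist}{dist}
\DeclareMathOperator{\im}{Im}
\DeclareMathOperator{\re}{Re}

\begin{document}

\title[Co-dimension of band edges]
{Band edges of periodic Schr\"odinger operators in dimension $d\ge4$
have co-dimension at least three}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
An edge of a spectral gap of a periodic operator is attained on an analytic
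set of quasimomenta. Berkolaiko and Kha found periodic quantum graphs for
which this set has co-dimension two.

We prove that this never happens for $-\Delta+V$ in $\R^d$, $d\ge4$. For every
lattice and every smooth real periodic potential, every gap edge is attained
on a set of dimension at most $d-3$. No genericity or symmetry is assumed.
The bound follows from a theorem on the complex Fermi variety: outside a set of
dimension $d-3$, its only multiple points are double points that carry two
independent Bloch solutions.
\end{abstract}
\maketitle

\section{Introduction}

The spectrum of a periodic Schr\"odinger operator is the union of the ranges
of its band functions, which are defined on the torus of quasimomenta.
Effective masses, Green's function asymptotics and Liouville theorems at the
edge of a gap all depend on the set of quasimomenta where the edge is
attained. The standard results on these subjects assume that this \emph{edge
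set} is finite, see the survey \cite{Ku}.

The assumption holds at the bottom of the spectrum \cite{KS}. For a generic
potential, gap edges are simple by the theorem of Klopp and Ralston \cite{KR},
and Tao and Yang \cite{TY} recently proved that they are also isolated and
non-degenerate. A genericity theorem, however, gives no information about a
given crystal. Filonov and Kachkovskiy \cite{FK1} proved that in dimension two
the edge sets are finite for every potential. For $d\ge3$, the only published
bound for all potentials that we know of is $\dim\le d-1$, which is the absence
of flat bands \cite{Th}. For discrete Schr\"odinger operators on $\Z^d$, under
conditions on the period lattice, the bound $d-2$ was obtained in
\cite{Liu1,FK2}.

Co-dimension two is a natural barrier. The proofs in \cite{FK1,Liu1,FK2} use
that the edge set consists of multiple points of the complex Fermi variety, and
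multiple points have co-dimension two already for $V=0$. On graphs the barrier
is real. Berkolaiko and Kha \cite{BK} constructed periodic quantum graphs, in
dimension three and higher, whose edge sets have co-dimension two and keep it
under perturbations.

In this paper we pass this barrier for all smooth real potentials in $\R^d$,
$d\ge4$. We do so by determining what the co-dimension two singularities of the
Fermi variety are, and observing that none of them can produce a gap edge.

\section{The main result}

Let $V\in C^\infty(\R^d;\R)$ be periodic with respect to a lattice $\Gamma$, and
let $\Lambda=\{\beta:\beta\cdot\Gamma\subset2\pi\Z\}$. Fix $\lambda\in\R$ and put
$W=V-\lambda$. In the Fourier basis, the Floquet--Bloch transform of
$-\Delta+V-\lambda$ is the family of operators on $\ell^2(\Lambda)$
\[
  H(k)=D(k)+W,\qquad D=\diag(f_\beta),\quad f_\beta(k)=(k+\beta)^2,\quad
  W_{\beta\beta'}=\widehat W(\beta-\beta').
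\]
Here $k\in\C^d$, and $p^2=p\cdot p$ is the complex bilinear square. The
\emph{Fermi variety} is the set of $k\in\C^d/\Lambda$ with $\ker H(k)\neq0$.

Locally, a Schur complement reduces $H$ to a finite holomorphic matrix. Let
$\ord(k)$ be the order of vanishing of its determinant at $k$. This number does
not depend on the reduction, is invariant under holomorphic conjugation, and is
at least $\dim\ker H(k)$. The \emph{multiple points} form the analytic set
\[
  \Sigma=\{k\in\C^d/\Lambda:\ \ord(k)\ge2\}.
\]
We call a real point $k$ of the Fermi variety \emph{stationary} if the group
velocity $\langle\psi,\nabla_kH\,\psi\rangle$ vanishes for all
$\psi\in\ker H(k)$. A critical point of a simple band function, with critical
value $\lambda$, is an example.

\begin{thm}\label{main}
Let $d\ge4$, let $V$ be any smooth real periodic potential on $\R^d$, and let
$\lambda\in\R$.
\begin{enumerate}
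\item[(a)] We have $\dim_\C\Sigma\le d-2$. There is an analytic set
$\Sigma'\subset\Sigma$ with $\dim_\C\Sigma'\le d-3$ such that
\[
  \ord(k)=\dim\ker H(k)=2\qquad\text{for all }k\in\Sigma\setminus\Sigma'.
\]
\item[(b)] The stationary points lie in a real analytic set of dimension at
most $d-3$.
\item[(c)] If $\lambda$ is an edge of a spectral gap of $-\Delta+V$, then the
edge set $\{k\in\R^d/\Lambda:\ker H(k)\ne0\}$ has \textbf{dimension at most
$d-3$}.
\end{enumerate}
\end{thm}

The idea is as follows. We follow a $(d-2)$-dimensional component of $\Sigma$
to large $\im k$, until only two waves resonate. If the kernel is
one-dimensional there, the Bloch solution has to concentrate on one of the two
waves, and by continuity it cannot switch to the other. Complex conjugation
exchanges the waves. It acts as the antipodal map on a sphere $S^{d-3}$ along
which the component runs. This sphere is connected when $d\ge4$, which gives a
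contradiction. Most of the work goes into separating the two waves from all
other nearly resonant ones, whose number can grow as a power of $|\im k|$.

The use of large complex quasimomenta goes back to Thomas \cite{Th}, and its
application to edge sets to \cite{FK1}. The role of one-dimensional Hill
operators at infinity is known from \cite{KT,BKT}. For recent progress on the
related question of irreducibility of the Bloch variety, see \cite{Liu2}.
Section~\ref{prelim} collects the tools, and Theorem~\ref{main} is proved in
Section~\ref{proof}.

\section{Preliminaries and notation}\label{prelim}

We rescale so that non-zero vectors of $\Lambda$ have length at least $1$, and
write $b=\im k$. The letter $R$ is a large parameter. All statements are meant
for sufficiently large $R$, and $c,C,N,N',\dots$ are positive constants
independent of $R$. A quantity is \emph{negligible} if it is $O(R^{-N})$ for
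every $N$. We use Cauchy estimates without comment, and also the fact that two
or three independent lattice vectors span an area or volume at least $c$.

\subsection{Block diagonalization}
For a matrix indexed by $\Lambda$, put
$\|A\|_r=\sum_\delta(1+|\delta|)^r\sup_\beta|A_{\beta+\delta,\beta}|$. These are
algebra norms which dominate the operator norm, and $\|W\|_r<\infty$ for all $r$.
Given a partition of $\Lambda$ into classes, $A^\flat$ is the block diagonal part
of $A$. The next lemma is a form of the gauge transform, compare \cite{PS}.

\begin{lemma}\label{gauge}
Suppose that $|f_\beta-f_{\beta'}|\ge M$ on an open set whenever $\beta,\beta'$
lie in different classes and $|\beta-\beta'|\le B$. If $M\ge C\|W\|_0$, there is
a holomorphic $U=1+O(1/M)$ with
\[
  U^{-1}HU=D+W^\flat+K+\mathcal R,\qquad K=K^\flat .
\]
For each $r$ with $M\ge C\|W\|_r$ we have $\|K\|_r\le C_r/M$ and
$\|\mathcal R\|\le C_rB^{-r}$. If $B=\infty$, then $\mathcal R=0$.
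\end{lemma}

\begin{proof}
For a matrix $T$, put
$S_{\beta\beta'}=-T_{\beta\beta'}/(f_\beta-f_{\beta'})$ for the pairs in the
hypothesis, and $S_{\beta\beta'}=0$ otherwise. The map
$T\mapsto W+WS-ST^\flat$ is a contraction of the ball $\|T\|_r\le2\|W\|_r$. At
its fixed point,
\[
  H(1+S)-(1+S)(D+T^\flat)=[D,S]+T-T^\flat ,
\]
and the right side consists of entries of $T$ with $|\beta-\beta'|>B$. Take
$U=1+S$.
\end{proof}

The proof allows any holomorphic matrix in place of $W$. The fixed point is a
Lipschitz function of this matrix, and depends on $D$ only through the
differences $f_\beta-f_{\beta'}$.

\subsection{Polynomially many holomorphic functions}

\begin{lemma}\label{jensen}
Let $g$ be holomorphic with $|g|\le R^C$ for $|t|<R^c$, and let
$\max_{|t|\le2}|g|\ge R^{-N}$. Then $g$ has at most $N'=N'(c,C,N)$ zeros $t_j$
in $|t|\le4$, and $|g(t)|\ge R^{-N'}\prod|t-t_j|$ for $|t|\le2$.
\end{lemma}

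\begin{proof}
Jensen's formula bounds the number of zeros. Divide them out, and apply
Harnack's inequality to the logarithm of the modulus of the quotient.
\end{proof}

\begin{lemma}\label{stick}
Consider at most $R^C$ monic polynomials in $X$ of degree at most $C$, whose
coefficients are holomorphic and bounded by $R^C$ for $|t|<R^c$. For each $N$
there are $N'$ and discs of total radius at most $R^{-N}$ such that the
following holds along any path in $|t|\le2$ that avoids the discs.
\begin{enumerate}
\item[(a)] A continuous root of modulus at most $R^{-N'}$ at one time has
modulus at most $R^{-N}$ at all times.
\item[(b)] Suppose a continuous function $u$ is at each time within $R^{-N'}$
of some root. Then $u$ stays within $R^{-N}$ of any continuous root that is
initially within $R^{-N'}$ of it.
\end{enumerate}
\end{lemma}

\begin{proof}
(a) Let $\sum_{j\le n}c_j(t)X^j$ be one of the polynomials. Choose successively
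$N_n\ll N_{n-1}\ll\dots\ll N_0$, and let $j$ be the least index with
$\max_{|t|\le2}|c_j|\ge R^{-N_j}$. By Lemma~\ref{jensen}, $|c_j|\ge R^{-N_j'}$
outside discs of total radius $R^{-N-C}$. On the circle
$|X|=R^{-N_j'-N-C-1}$, the term $c_jX^j$ then dominates the higher terms. It
also dominates the lower terms, by the choice of $N_{j-1},\dots,N_0$. So no root
crosses this circle.

(b) Apply (a), with a larger $N$, to the polynomials whose roots are the
differences of the given roots. Label all roots continuously along the path, and
call two of them linked if they come within $2R^{-N'}$ of each other. Linked
roots are close at all times. The closed sets of times at which $u$ is within
$R^{-N'}$ of a given root cover an interval. Hence any two roots that occur are
joined by a chain of at most $CR^C$ links.
\end{proof}

A map $G$ from a part of $\C^n$ to $\C^q$ will be called \emph{regular at
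$k_1$} if there are a $q$-dimensional subspace $T$ and an open set
$0\in\cU\subset T$ of diameter at most $R^C$ with these properties. The map $G$
is holomorphic and bounded by $R^C$ in the $R^{-C}$-neighborhood of $k_1+\cU$.
It satisfies $|G|\ge R^{-C}$ on $k_1+\partial\cU$, and it has at most $C$ zeros
in $k_1+\cU$, counted with multiplicity.

\begin{lemma}\label{avoid}
Let $Y\ni k_1$ be an analytic set of pure dimension $n-q+1$ in a ball
$|k-k_1|<r$, where $r\ge R^{-C}$. Given at most $R^C$ maps $G$ that are regular
at $k_1$, there is a point of $Y$ at which all of them satisfy $|G|\ge R^{-N}$.
Here $N$ depends only on $C$ and $n$.
\end{lemma}

\begin{proof}
Decrease $r$ to a small power of $R$. We may discard the maps with
$|G(k_1)|\ge R^{-C}/2$, and for the others $\cU$ contains the ball of radius
$r$. Write $k=k_1+x+y$ with $x\in T$, $y\perp T$, and take orthonormal
coordinates $x_i$ in $T$. The monic polynomials
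\begin{equation}\label{norm}
  P_i(X;\eta,y)=\prod_{x\in\cU:\ G(k_1+x+y)=\eta}(X-x_i)
\end{equation}
have bounded degree and are holomorphic for $|\eta|<R^{-C}/2$, $|y|<2r$. Put
$Q_{il}(k)=\partial_X^lP_i(x_i;0,y)$. Since $P_i(x_i;G(k),y)=0$ for small $G(k)$,
\begin{equation}\label{loj}
  |Q_{i0}|\le R^{C'}|G| .
\end{equation}

We may assume that $Y$ is irreducible. Take a holomorphic $h$, not identically
zero on $Y$, which vanishes on the singular locus of $Y$ and at the zeros of
those $Q_{il}$ that are not identically zero on $Y$. Maximize
\[
  R^{-C''}\sum_{G,i,l}|Q_{il}|-|k-k_1|^2+\alpha\log|h|
\]
over $Y\cap\{|k-k_1|\le r/2\}$. If $C''$ is large and $\alpha>0$ is small, the
maximum is at an interior smooth point. The Levi form of $|Q|$ is
$|dQ|^2/4|Q|$. Therefore $|dQ_{il}(u)|^2\le4R^{C''}|Q_{il}|$ at this point, for
all unit vectors $u$ tangent to $Y$.

For a given $G$, a count of dimensions gives such a vector $u$ in $T$. Choose
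$i$ with $|u_i|^2\ge1/q$. Then $|Q_{i,l+1}|^2\le4qR^{C''}|Q_{il}|$ for all $l$.
The top derivative of $P_i$ is at least $1$, so $|Q_{i0}|$ is bounded below by a
power of $R$. Now use \eqref{loj}.
\end{proof}

\subsection{A planar resolvent bound}
The lattice point counts here and in Lemma~\ref{three} are variants of
Jarn\'{\i}k's argument \cite{Ja}.

\begin{lemma}\label{planar}
Fix a plane $E$ spanned by vectors of $\Lambda$, and $b_E\in E\setminus\{0\}$. Let
\[
  A(w)=\diag\big((x+ib_E)^2-w\big)+Y(w),
\]
where $x$ runs over any translate of $\Lambda\cap E$ in $E$. Suppose that
$|w_0|\le CR^2$, that $Y$ is holomorphic for $|w-w_0|<cR$, that
$\|Y\|_r\le C_r$ for each $r$, and that $Y_{xx}=\widehat W(0)+O(R^{-0.9})$. Then
there is a set $S\ni w_0$ of boundedly many points such that
\[
  \|A(w)^{-1}\|\le R^{N}\dist(w,S)^{-N}\qquad\text{for }|w-w_0|\le1/R .
\]
\end{lemma}

\begin{proof}
Put $\rho=|w_0|^{1/2}$. If $\rho$ is bounded, reduce $A$ on a large fixed disc
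to a bounded matrix of bounded size. It has a bounded inverse at a large
negative $w$, so Jensen's formula and Harnack's inequality give the claim.

Let $\rho$ be large. Take a large constant $C_0$ and put
\[
  \mathcal J=\{x:|(x+ib_E)^2-w_0|\le4C_0\}.
\]
For $|w-w_0|\le3C_0$, the Schur complement on $\mathcal J$ is
$\diag((x+ib_E)^2-w)+Y'$, where $\|Y'\|_0$ is bounded independently of $C_0$.
All the norms $\|Y'\|_r$ are bounded too, by the Neumann series and the
inequality $\|T^n\|_r\le n^{r+1}\|T\|_r\|T\|_0^{n-1}$. The set $\mathcal J$ lies
in a strip of bounded width, and within $O(1/\rho)$ of a circle of radius
$\rho'\sim\rho$. So it consists of two pieces of diameter $O(\rho^{1/2})$.

Call $x\in\mathcal J$ special if $|(x+\delta)^2-x^2|<\rho^{0.4}$ for some
$\delta\in\Lambda\cap E$ with $0<|\delta|\le\rho^{0.01}$. In one piece all such
$\delta$ are parallel, since otherwise $|x|\le C\rho^{0.52}$. The component of a
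special $x$ orthogonal to $\delta$ has length $\rho'+O(\rho^{-0.2})$, while
lattice lines parallel to $\delta$ are at least $c\rho^{-0.01}$ apart. Hence the
special points lie on two lines, and there are $O(\sqrt{C_0})$ of them. For
large $C_0$, their block therefore has determinant of modulus at least $1$ at
some $w$ with $|w-w_0|\le C_0$. By Jensen and Harnack, its modulus is at least
$c\prod|w-w_j|$ near $w_0$, with boundedly many factors.

For any other $x\in\mathcal J$ the diagonal entry is
$(x+ib_E)^2-w+\widehat W(0)+O(\rho^{-0.4})$. The rest of its row and column is
$O(\rho^{-r})$ for every $r$. Consider those $x$ whose entry is at most
$\rho^{-0.39}$ in modulus at $w_0$. They form two sets of width
$O(\rho^{-0.39})$ and diameter $O(\rho^{0.305})$. The areas are $o(1)$, so each
set is collinear. It then has at most two points, because $x^2$ is constant on
it up to $o(1)$.

On the disc $|w-w_0|\le\rho^{-1/2}$, eliminate all indices except these four and
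the special ones. What remains is a bounded matrix of bounded size. Up to
$O(\rho^{-r})$ for every $r$, its determinant is a function with boundedly many
zeros and modulus at least $c\prod|w-w_j|$. This function is at least
$\rho^{-C}$ in modulus on some circle of radius comparable to $\rho^{-1/2}$.
Rouch\'e's theorem and the minimum principle finish the proof.
\end{proof}

\section{Proof of the main result}\label{proof}

Throughout this section, $Z\subset\Sigma$ is an irreducible analytic subset of
$\C^d/\Lambda$ of dimension $m=d-2$. We use the same letter for its lift to
$\C^d$. In Section~\ref{blocks} an integer $\nu$ will appear, which depends only
on $\|W\|_0$. We put
\[
  \eps=\min\{10^{-3},1/(50\nu)\},\qquad \theta=\eps/(10d^2).
\]

\subsection{A point with at most one resonant direction}

\begin{prop}\label{rankone}
There are points $k_0\in Z$ with arbitrarily large $R=|b_0|$, where
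$b_0=\im k_0$, such that all $\delta\in\Lambda$ with
\begin{equation}\label{res}
  |\delta|\le R^\theta,\qquad|\delta\cdot b_0|\le R^{1-\eps}
\end{equation}
lie on one line.
\end{prop}

\begin{proof}
Suppose instead that \eqref{res} has two independent solutions $\delta,\delta'$
at every point of $Z$ with large $|b|$.

\emph{Step 1: $Z$ is algebraic.} By the Borel--Cantelli lemma, almost every
linear map $\pi:\R^d\to\R^m$ satisfies
$|\det(\pi,\delta,\delta')|\ge c(|\delta|+|\delta'|)^{-2d^2}$ for all independent
$\delta,\delta'\in\Lambda$. Cramer's rule gives
$|b|\le C|b|^{\eps/2}(|\pi b|+|b|^{1-\eps})$ on $Z$ for large $|b|$. Thus
$\phi=|\pi b|$ is proper on $Z$. Since $(dd^c\phi)^m=0$ where $\phi>0$, Stokes'
theorem gives
\[
  \int_{Z\cap\{\phi<r\}}(dd^c\phi^2)^m
  =(2r)^m\int_{Z\cap\{\phi=r\}}d^c\phi\wedge(dd^c\phi)^{m-1}=Cr^m .
\]
Summing over finitely many $\pi$ whose $m$-forms form a basis, we find that
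$Z\cap\{|b|<r\}$ has volume $O(r^m)$.

Identify $\C^d/\Lambda$ with $(\C^*)^d$, with coordinates $z_j$. The function
$\Phi=\log(1+\sum|z_j|^2)$ is $O(1+|b|)$. Apply Stokes' theorem to
$\max\{\Phi,C(|b|^2/r-2r)\}$ on $Z\cap\{|b|<3r\}$. It shows that
$\int_{Z\cap\{|b|<r\}}(dd^c\Phi)^m$ is bounded, so $Z$ has finite Fubini--Study
volume. By Bishop's theorem \cite{Bi}, a pure-dimensional analytic set of finite
volume in the complement of a subvariety has analytic closure. By Chow's
theorem, $Z$ is algebraic.

\emph{Step 2: a flat end.} We may assume that $z'=(z_1,\dots,z_m)$ are
algebraically independent on $Z$. Then $z_{m+1}$ and $z_{m+2}$ are roots of
polynomials over $\C[z']$. Let $(\log|z_j|)_{j\le m}$ tend to infinity in a
narrow cone around a generic direction. Each coefficient is then a monomial, up
to an exponentially small relative error. By the Newton polygon so is each root,
with rational exponents. Hence there are a real $m$-dimensional subspace $L$, an
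open cone $\mathcal C\subset L$ and $\kappa\in L^\perp+iL^\perp$ such that
\begin{equation}\label{end}
  \dist(\kappa+k',Z)\le Ce^{-c|\im k'|}\qquad\text{for }k'\in L+i\mathcal C .
\end{equation}

We claim that $E=L^\perp$ is spanned by vectors of $\Lambda$. For large $r$ and
each unit $\omega\in\mathcal C$, our assumption gives independent
$\delta,\delta'$ of length $O(r^\theta)$ whose products with $\omega$ are
$O(r^{-\eps})$. One pair serves a set of $\omega$ of measure at least
$cr^{-2d\theta}$, so its projections to $L$ are $O(r^{2d\theta-\eps})$. Three
such vectors span a volume $o(1)$ and are therefore dependent. Thus the pairs
for $r$ and $2r$ span the same plane. Letting $r=2^j\to\infty$, we see that this
plane is $E$.

\emph{Step 3: there is no flat end.} To contradict \eqref{end}, it suffices to
find $k'\in L+i\mathcal C$ with $|\im k'|$ comparable to $R$ and
$\|H(\kappa+k')^{-1}\|\le R^N$.

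If $\kappa$ is real, we use Thomas' argument. The space $L$ is spanned by
periods, so there is $v\in\Gamma\cap\mathcal C$. For $k'=(\pi|v|^{-2}+iR)v$ we
have $|\im f_\beta|\ge2\pi R$ for all $\beta$.

Otherwise, choose a unit $\omega\in\mathcal C$ with
$|\omega\cdot\delta|\ge c|\delta|^{-d-1}$ for $\delta\in\Lambda\setminus E$. Put
$k'=(iR+t)\omega$, $|t|<2$. Apply Lemma~\ref{gauge} to the cosets of
$\Lambda\cap E$, with $B=R^\theta$ and $M=R^{0.9}$. Let $\beta_L$ be the
projection of a coset to $L$. The blocks with $|\beta_L|\ge CR$ have bounded
inverses. The other $O(R^d)$ blocks have the form in Lemma~\ref{planar}, with
$b_E=\im\kappa$ and $w=-(k'+\beta_L)^2$. Here $w$ is univalent in $t$ and
$|dw/dt|\ge R$. That lemma produces at most $R^C$ exceptional values of $t$ for
the disc $|t|\le1$. At distance $R^{-C-1}$ from all of them, the inverses of the
blocks are bounded by a power of $R$. The remainder is negligible, so the same
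holds for $H^{-1}$.
\end{proof}

\subsection{Splitting the operator into small blocks}\label{blocks}

We fix a sequence of points $k_0$ as in Proposition~\ref{rankone}, and pass to
subsequences freely. Choose a primitive $\gamma_0\in\Lambda$ with
$|\gamma_0|\le R^\theta$ such that $\Z\gamma_0$ contains all solutions of
\eqref{res}. Put
\[
  e=\gamma_0/|\gamma_0|,\qquad s=k\cdot e,\qquad x_\beta=(k+\beta)\cdot e,
  \qquad M=R^{0.3}.
\]
The subscript $\perp$ denotes projection to $e^\perp$. The cosets of
$\Z\gamma_0$ will be called \emph{lines}. Distinct lines are at least
$cR^{-\theta}$ apart, and three non-coplanar lines project to a triangle of area
at least $cR^{-\theta}$.

Take a \emph{base point} $k_1$ with $|b_1-b_0|\le R^{0.96}$, and consider the
domain
\[
  \Omega=\{|k-k_1|<R^{1-2\eps},\ |s-s_1|<M/4\}.
\]
Call $\beta$ \emph{free} if $|x_\beta(k_1)|\ge M$. Let each free index be a class
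by itself, and let the remaining indices of each line form one class. Then
Lemma~\ref{gauge} applies on $\Omega$ with $B=R^\theta$. Indeed, for different
lines $\im(f_\beta-f_{\beta'})=2b\cdot(\beta-\beta')$ is large, and on one line
\begin{equation}\label{factor}
  f_\beta-f_{\beta'}=(x_\beta-x_{\beta'})(x_\beta+x_{\beta'}).
\end{equation}
So $U=1+O(1/M)$ makes $H$ block diagonal, up to a negligible error. For a union
$I$ of classes, let $H_I$ be the corresponding part of $D+W^\flat+K$.

If there are non-free indices, we restrict $\Omega$ to $|s-s_1|<1/12$ whenever
we use them, and split their classes further. On a line, at most two of the
numbers $|\re x_\beta(k_1)|$ fall in an interval $[j,j+1)$. Each such interval
thus contains a gap of length $1/3$. Cut at one such gap for each $j\ge M_1$,
where $M_1$ is a large constant, and call the resulting groups \emph{packets}.
They have at most $\nu=2M_1+4$ elements. Between different packets,
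\eqref{factor} is at least $(M_1-1)/6$ in modulus. Lemma~\ref{gauge} with
$B=\infty$ separates the packets exactly, by a bounded conjugation.

A \emph{block} is a free index or a packet. Its matrix and determinant are
\begin{equation}\label{block}
  A_j=\diag(f_\beta)+Y_j(s)+O(1/M),\qquad g_j=\det A_j .
\end{equation}
Here $Y_j$ is holomorphic and bounded, and $Y_j=\widehat W(0)$ for a free index.
If $|g_j(k)|\le1$, the block has a \emph{resonant index} $\beta$, meaning that
$|f_\beta(k)|\le C$. In that case $|k+\beta|\le CR$. So only $O(R^d)$ blocks
matter, and their $g_j$ are bounded by $R^C$. We ignore the others, which have
bounded inverses.

Two indices $\beta$ and $\beta'=\beta+\gamma$ on different lines form a
\emph{steep pair} if $|\gamma\cdot e|>R^{0.62}|\gamma_\perp|$. If both are
resonant, the identity
$f_{\beta'}-f_\beta=(x_\beta+x_{\beta'})\,\gamma\cdot e+O(R|\gamma_\perp|)$ gives
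$|x_\beta+x_{\beta'}|\le CR^{0.38}$. Hence
\begin{equation}\label{steep}
  |x_\beta|,\ |x_{\beta'}|\ge R^{0.6},
\end{equation}
and both indices are free.

\begin{lemma}\label{three}
Let $|k-k_1|\le C$, and let $|s-s_1|\le1/24$ if there are packets. Suppose three
blocks satisfy $|g_j(k)|\le1/R$. Then $(g_1,g_2,g_3)$ is regular at $k$ in each
of these cases:
\begin{enumerate}
\item[(i)] all three are free;
\item[(ii)] two form a steep pair of free indices, and the third is a packet;
\item[(iii)] they lie on three non-coplanar lines.
\end{enumerate}
\end{lemma}

\begin{proof}
Choose resonant indices $\beta_j$. Put $p_j=k+\beta_j$ in cases (i) and (ii), and
$p_j=(k+\beta_j)_\perp$ in case (iii). The differences of the $p_j$ are real.
Let $h$ be the least height of the triangle they form. In case (iii),
$h\ge cR^{-1-\theta}$.

In the other cases, let the foot of this height be
$\alpha\beta_1+(1-\alpha)\beta_3$. It divides the longest side, of length $\ell$,
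into parts $\ell_1$ and $\ell_3$, and
\[
  \ell_1\ell_3=\alpha f_{\beta_1}+(1-\alpha)f_{\beta_3}-f_{\beta_2}+O(Rh).
\]
In case (i) the combination of the $f_{\beta_j}$ is $o(1)$. If $h\le1/2$, then
$\ell_1\ell_3\ge c\ell$, so $h\ge c\ell/R>0$. Then also $h\ell\ge c$, and
$h\ge cR^{-1/2}$ follows. In case (ii) all sides exceed $R^{0.59}$ by
\eqref{steep}, so $h\ge1$.

Let $\Pi$ be the real plane spanned by the sides, and let $n$ be a real unit
vector orthogonal to it. In case (iii) take $n\perp e$. In cases (i) and (ii)
the projection of $b$ to $\Pi$ is $O(1/h)$, so we can arrange
$|p_1\cdot n|\ge R/2$. Let $T$ be the complex span of $\Pi$ and $n$, and put
$z_j(v)=(p_j+v)^2-p_j^2$ for $v\in T$. The map $z$ has degree two. Let $\cU$ be
the component of $0$ in $\{|z_j|<\varrho_j,\ j=1,2,3\}$, where
$\varrho_j\in[\varrho,2\varrho]$. We take $\varrho=R^{-1/4}$ in case (i), and
$\varrho=R^{-10\eps}$ otherwise.

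Write $v=u+tn\in\cU$. The differences $z_j-z_1$ give $|u|\le C\varrho/h$, and
then $|t(t+2p_1\cdot n)|\le CR\varrho/h$. As $\cU$ is connected, we obtain
$|v|\le CR^{1/4}$, $|v|\le C$ and $|v|\le R^{1-4\eps}$ in the three cases. In
case (ii), steepness gives $|v\cdot e|\le R^{-0.61}$. In case (iii),
$v\cdot e=0$. So we stay in the domain of the three blocks, and
\[
  A_j(k+v)=A_j(k)+z_j(v)+O(1/M).
\]

Choose the circle $|z_j|=\varrho_j$ at distance $c\varrho$ from the eigenvalues
of $-A_j(k)$. This matrix is diagonal up to a bounded term. By the maximum
principle, $\|(A_j(k)+z_j)^{-1}\|\le C\varrho^{-\nu}$ on the circle, and the
bound is $C/\varrho$ for a free block. In all cases it is $o(M)$. Thus on each
face of $\partial\cU$ one of the $g_j$ is at least $R^{-C}$ in modulus, and
remains so when the terms $O(1/M)$ are scaled down to zero. By this homotopy
there are at most $2\nu^3$ zeros.
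\end{proof}

\subsection{A point where the other blocks can be eliminated}

Let $P_I$ be the coordinate projection onto $I\subset\Lambda$. We say that $k$
is \emph{$N$-good for $I$} if
\begin{equation}\label{good}
  \|H(k)\psi\|\ge R^{-N}\|\psi\|\qquad\text{whenever }\|P_I\psi\|\le\|\psi\|/2 .
\end{equation}
This notion does not refer to a base point. Suppose that $I$ is a union of
classes. Since $U=1+o(1)$, condition \eqref{good} is equivalent, up to a change
of $N$, to $|g_j(k)|\ge R^{-N}$ for all blocks outside $I$. These blocks can
then be eliminated on a ball of radius $R^{-N'}$ about $k$, which leaves $H_I$
plus a negligible term.

\begin{prop}\label{goodpoint}
For some $N$, along a subsequence, there is $k_*\in Z$ with
$|b_*-b_0|\le11R^{0.95}$ which is $N$-good for a set $I$ of one of two types.
\begin{enumerate}
\item[(A)] $I$ is a line.
\item[(B)] $I$ is a pair of indices, each with
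$f_\beta(k_*)+\widehat W(0)=o(1)$. Either the pair is steep, or
$|\im s_*|\ge2M$.
\end{enumerate}
\end{prop}

\begin{proof}
Let $Z_0$ be the compact set $Z\cap\{|b-b_0|\le10R^{0.95}\}$. For a base point
$k_1\in Z_0$, apply Lemma~\ref{avoid} to $Z$ and to all triples covered by
Lemma~\ref{three}. Use a ball so small that the blocks with $|g_j(k_1)|>1/R$
stay above $1/2R$. We obtain $k_2\in Z$ with $|k_2-k_1|\le1/R$ and an exponent
$N_1\ge2$ with the following property. Call a block \emph{small} if
$|g_j(k_2)|<R^{-N_1}$. Then no three small blocks are of type (i), (ii) or (iii).

Suppose that $|\im s_1|\ge3M$ for some $k_1\in Z_0$. Then all indices are free,
so at most two blocks are small. There cannot be fewer, because $k_2\in\Sigma$
and $|dg_j|\ge R$. This is (B).

Assume now that $|\im s|<3M$ on $Z_0$, and choose $k_1$ to maximize
\begin{equation}\label{max}
  \im s-R^{-0.65}|b-b_0|
\end{equation}
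over $Z_0$. Then $|b_1-b_0|\le6R^{0.95}$. Assume also that (A) fails for every
$N$. This means that, uniformly,
\begin{equation}\label{two}
  \text{at each point of $Z_0\cap\Omega$, two blocks on different lines have
  negligible $g_j$.}
\end{equation}
The small blocks therefore occupy at least two lines, and by (iii) they lie in
one plane $\Pi$. If resonant indices of two of them form a steep pair, there is
no third small block by (i) and (ii), and we have (B). Suppose there is no such
pair. We will find a point of $Z_0$ where \eqref{max} is larger.

\emph{Step 1: a slice.} Let $n_1\perp e$ be a unit vector parallel to $\Pi$. A
non-steep resonant pair has $|b_2\cdot\gamma|\le C$, which gives
$|b_2\cdot n_1|\le R^{0.93}$. So there is a unit vector $n_2\perp\Pi$ with
$b_2\cdot n_2\ge R/2$. Consider the slice
\[
  k=k_2+R^{-0.02}te+u_1n_1+u_2n_2,\qquad|t|<R^{0.01},\quad|u_1|,|u_2|<R^{0.995}.
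\]
Take two blocks $i,j$ on different lines of $\Pi$, and let $\gamma$ be a
difference of their indices. Within a block the $f_\beta$ differ by $O(M^2)$.
Hence any two points of the slice at which both blocks have resonant indices
satisfy
\begin{equation}\label{drift}
  |\Delta u_1|\le\frac{|\Delta s|\,|\gamma\cdot e|+CM^2}{|\gamma_\perp|},\qquad
  |\Delta u_2|\le C(1+|\Delta u_1|).
\end{equation}
The first inequality comes from $f_{\beta+\gamma}-f_\beta$, and the second from
$f_\beta$.

Consider the pairs $i,j$ that have such a point with $|u|\le R^{0.7}$. By
\eqref{drift}, all their resonant points have $|u|\le CR^{0.99+\theta}$, which is
far from the boundary. A homotopy to the diagonal parts shows that $(g_i,g_j)$
has at most $\nu^2$ zeros $u$ for each $t$. As in \eqref{norm}, the coordinates
of these zeros are the roots of monic polynomials $P^1_{ij}$ and $P^2_{ij}$,
holomorphic in $t$. As in \eqref{loj}, if $g_i$ and $g_j$ are negligible at a
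point, then $u_1$ and $u_2$ are negligibly close to roots of $P^1_{ij}$ and
$P^2_{ij}$.

For each block $l$ outside $\Pi$, form also the monic polynomial $P_{ijl}$ whose
roots are the values $g_l(t,u_1,u_2)$, with $u_1$ and $u_2$ running over the
roots of $P^1_{ij}$ and $P^2_{ij}$.

\emph{Step 2: a path.} Take $N_2\gg N_1$. Apply Lemma~\ref{stick}(a) to the
$P_{ijl}$ with $N=N_2$, and let $N_3\ge N_2$ be the resulting exponent. Then
apply Lemma~\ref{stick}(b) to the $P^1_{ij}$ and $P^2_{ij}$ with
$N=N_4\gg N_3$. Let $t$ move from $0$ horizontally, by $O(R^{-N_2})$, to a
vertical line that misses all exceptional discs. Then let it move up to
$\im t=1$.

We lift this path to $Z$ within the slice, starting from $k_2$, for as long as
\begin{equation}\label{stay}
  |u|\le R^{0.65},\qquad|g_l|\ge R^{-N_3}/4\quad\text{for all $l$ outside $\Pi$}.
\end{equation}
Consider a ball of radius $R^{-N_3-C}$ about a point of $Z$ satisfying
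\eqref{stay}. By \eqref{two}, at all points of $Z$ in the slice and in this ball,
$u$ is negligibly close to one of at most $R^C$ pairs of roots. Therefore $Z$
contains no curve of the slice through the center on which $t$ is constant. So
the intersection of $Z$ with the slice is locally a branched cover of the
$t$-plane, and the path can be lifted.

On the horizontal part each root moves by at most $R^{C-N_2/\nu^2}$. By
connectedness, so does $u$, with a larger $C$. The blocks that are not small thus
stay above $R^{-N_1}/2$. In particular, the two blocks $i,j$ given by
\eqref{two} at the corner of the path are small, and their resonant indices at
$k_2$ are not steep.

On the vertical part, $u_1$ and $u_2$ stay within $R^{-N_4}$ of continuous roots
of $P^1_{ij}$ and $P^2_{ij}$, by Lemma~\ref{stick}(b). Then \eqref{drift} gives
$|u|\le CR^{0.62}$, and Lemma~\ref{stick}(a) gives $|g_l|\ge R^{-N_3}/2$. So
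\eqref{stay} holds with strict inequalities, and the lift reaches the end of the
path. There $\im s$ has increased by $R^{-0.02}$, while the second term of
\eqref{max} has changed by $O(R^{-0.03})$. This contradicts the choice of $k_1$.
\end{proof}

\subsection{The two waves}

Fix $k_*$ and $I$ as in Proposition~\ref{goodpoint}. For $\gamma\in\Lambda$ put
\[
  \tau k=-\bar k-\gamma,\qquad(J\psi)_\beta=\overline{\psi_{\gamma-\beta}} .
\]
Since $V$ and $\lambda$ are real,
\begin{equation}\label{sym}
  H(\tau k)\,J=J\,H(k).
\end{equation}

\begin{lemma}\label{model}
After a lattice translation of $k_*$, and along a subsequence, there are a real
unit vector $\hat\gamma$, a vector $\gamma\in\Lambda\cap\R\hat\gamma$, real
numbers $c_*$ and $v\ge c$, and orthonormal $\psi_1,\psi_2\in\ell^2(I)$ with
$\gamma-I=I$ and $J\psi_1=\psi_2$, such that the following holds. Write
$k=-\gamma/2+\xi\hat\gamma+k'$ with $k'\perp\hat\gamma$, and put
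\[
  z_1=k'^{\,2}-c_*-v\xi,\qquad z_2=k'^{\,2}-c_*+v\xi .
\]
Then $z(k_*)=o(1)$. For $|z|<c$, the compression of $H_I$ to
$\{\psi_1,\psi_2\}^\perp$ has a bounded inverse, and the Schur complement is
\begin{equation}\label{M}
  \cM=\diag(z_1,z_2)+O(|z|^2)+o(1).
\end{equation}
The eliminated component of a solution is $O(|z|)+o(1)$ relative to its norm.
All this is uniform over base points with $z=o(1)$ and $|b-b_*|\le C$.
\end{lemma}

\begin{proof}
In case (B), translate so that $I=\{0,\gamma\}$. Take the two coordinate vectors
as $\psi_1,\psi_2$, and
\begin{equation}\label{pair}
  v=|\gamma|,\qquad\hat\gamma=\gamma/|\gamma|,\qquad
  c_*=-\gamma^2/4-\widehat W(0).
\end{equation}
Both indices are free for the base points in question, and their blocks are
$z_j+\xi^2+O(1/M)$.

In case (A), translate so that $0\in I$ is resonant. Suppose first that
$|s(k_*)|+|\gamma_0|\to\infty$. By \eqref{factor}, along a subsequence,
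$f_\beta\to\infty$ uniformly on $I\setminus\{0\}$, with at most one exception
$\gamma$. For this exception $f_\gamma$ is bounded and $|\gamma|\to\infty$. If
there were no exception, $H_I$ would reduce at fixed $s$ to the scalar
$f_0+\widehat W(0)+o(1)$. Its zeros are simple, contrary to $k_*\in\Sigma$. So we
may use \eqref{pair} again. As $\widehat W(\pm\gamma)\to0$, we get
$\cM=\diag(z_1,z_2)+o(1)$ on bounded sets of $z$. Then $k_*\in\Sigma$ forces
$z(k_*)=o(1)$.

In the remaining case we may assume that $\gamma_0$ is fixed, and that the values
of $(s,k_\perp^2)$ at $k_*$ converge to $(s_\infty,c_*)$. Then $H_I$ converges in
the norm resolvent sense to $\mathcal L(s)+k_\perp^2$. Here $\mathcal L(s)$ is
the Hill operator with quasimomentum $s$ and with the real potential formed by
the Fourier coefficients $\widehat W(j\gamma_0)$. The limit family has a multiple
point at $(s_\infty,c_*)$.

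Suppose its kernel there is one-dimensional. Let $\varphi,\varphi^*$ be the
Floquet solutions with reciprocal multipliers. The two partial derivatives of the
determinant vanish, so $\int\varphi^*\varphi=\int\varphi^*\varphi'=0$ over a
period. The second equation says that the Wronskian is zero. Hence
$\varphi^*$ is proportional to $\varphi$, and the multiplier is $\pm1$. The
problem is then self-adjoint and $\varphi$ may be taken real. This contradicts
the first equation.

Thus the kernel is two-dimensional and the monodromy matrix is $\pm1$. So $c_*$
is real and $\gamma=-2s_\infty e\in\Lambda$. Take $\hat\gamma=e$. In a real
orthonormal basis of solutions, the compression of $-2i\,d/dx$ is imaginary and
antisymmetric. It is non-zero because the Wronskian is. Its eigenvalues are
therefore $\mp v\ne0$, with complex conjugate eigenvectors $\psi_1,\psi_2$. Now
\eqref{M} is first order perturbation theory.
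\end{proof}

Let $n$ be the unit vector along $\im k_*'$. Write $k'=\eta n+y$, where
$y\perp\hat\gamma,n$, so that $y\in\C^{d-2}$. The value $y_*$ at $k_*$ is real,
$|y_*|\le CR$, and
\[
  \eta^2=c_*-y^2+(z_1+z_2)/2,\qquad c_*-y_*^2=-(1+o(1))R^2 .
\]
Take the branch $\im\eta>0$. Then $(z,y)$ are coordinates for $|z|<c$ and $y$
within $cR$ of the sphere
\[
  \mathbb S=\{y\in\R^{d-2}:|y|=|y_*|\},
\]
and $k$ is a uniformly Lipschitz function of them. Over $\mathbb S$ we have
$b=b_*+O(1)$. In these coordinates
$\tau(z_1,z_2,y)=(\bar z_2,\bar z_1,-\bar y)$.

Consider a base point $k_1$ with $z=o(1)$ and $\dist(y_1,\mathbb S)\le1$. Its
blocks are defined for $|z|<c$ and $|y-y_1|<R^{0.1}$. Indeed, either there are
no packets, or the pair is steep and $s$ varies by $o(1)$, or we are in case (A)
and $s$ is determined by $z$. In case (A) the blocks are defined for
$|y-y_1|<R^{0.94}$.

By \eqref{M}, $\det\cM$ has a unique critical point $z(y)=o(1)$ in the variables
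$z$, and it is non-degenerate. Let $\cX$ be the graph of $z(y)$. Near a good
point of $\cX$, the full operator $H$ reduces to a matrix $\widetilde\cM$ that
differs negligibly from $\cM$. The critical points in $z$ of
$\det\widetilde\cM$ form a graph $\widetilde\cX$, which is negligibly close to
$\cX$ and locally contains $\Sigma$. Conversely, a good point of $\Sigma$ in this
chart is negligibly close to $\cX$, so it lies on $\widetilde\cX$. In particular,
\begin{equation}\label{local}
  Z=\Sigma=\widetilde\cX\ \text{ near }k_*,\qquad\ord(k_*)=2 .
\end{equation}

\begin{lemma}\label{chain}
There is a finite chain of connected graphs $\widetilde\cX$, contained in $Z$
and overlapping in open sets, which joins $k_*$ to $\tau k_*$.
\end{lemma}

\begin{proof}
We first show that each point of $\cX$ with $|y-y_1|\le1$ is within $C/R$ of an
$N_0$-good point of $\cX$, where $N_0$ does not depend on the base point. Only
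the blocks $l$ outside $I$ with $|g_l|\le1/R$ at the given point need attention.

In case (B), the two blocks of $I$ vanish on $\cX$. The claim follows from
Lemma~\ref{three}(i),(ii) and Lemma~\ref{avoid} with $Y=\cX$.

In case (A), $H_I$ depends only on $z$, up to $O(1/M)$. So $z$ and $s$ are
constant on $\cX$ up to $O(1/M)$. For $\beta$ in the block $l$, this gives
\[
  f_\beta=2k_\perp\cdot\beta_\perp+\mathrm{const}+O(R^{0.7})
  \qquad\text{on }\cX .
\]
Rotate $k_\perp$ by the angles $\pm R^{-0.1}$ in a real plane containing
$\beta_\perp$ and $b_\perp$. For one of the signs, $k_\perp\cdot\beta_\perp$
changes by at least $cR^{0.8-\theta}$. Hence $|g_l|\ge1$ at a point of $\cX$ at
distance $O(R^{0.9})$. Apply Lemma~\ref{jensen}, rescaled by this distance, on
the complex $y$-line through the two points. It shows that $g_l|_{\cX}$ is
regular, with $q=1$. Lemma~\ref{avoid} in the variable $y$ proves the claim.

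Next, let $k_1\in Z$ be an $N$-good base point, and let $y_2$, with
$|y_2-y_1|\le1$, give an $N$-good point of $\cX$. Apply Lemma~\ref{jensen} to all
$g_l|_{\cX}$ on the complex line through $y_1$ and $y_2$. Neighborhoods of both
points of radius $R^{-N'}$ are good. Some segment between these neighborhoods
misses all the zeros, of which there are at most $R^C$, by $R^{-N'-C-1}$. So the
two points are joined by a path of $N''$-good points. The graph $\widetilde\cX$
extends along this path, and it lies in $Z$ by the identity theorem.

Since $d\ge4$, the sphere $\mathbb S$ is connected. Move along it from $y_*$ to
$-y_*$ in steps of length at most $1/2$, each time choosing an $N_0$-good point
as the next target. The exponents therefore do not accumulate. The last target
is $\tau k_*$, which is a good point of $\Sigma$ by \eqref{good} and \eqref{sym}.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{main}]
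We first show that $\dim\ker H\ge2$ on $Z$. Otherwise
$Z_2=\{k\in Z:\dim\ker H(k)\ge2\}$ is a nowhere dense analytic subset of $Z$.
After a negligible displacement we may assume that $k_*\notin Z_2$.

Take a point of the chain of Lemma~\ref{chain} outside $Z_2$. There
$\widetilde\cM$ has rank one. Let $\chi$ and $\chi^*$ be its unit right and left
null vectors. The derivatives of the determinant vanish, so
$\chi^*(\partial_{z_j}\widetilde\cM)\chi=0$. By \eqref{M},
\[
  \chi_1^*\chi_1=o(1),\qquad\chi_2^*\chi_2=o(1).
\]
One component of $\chi^*$ has modulus at least $1/\sqrt2$, so one component of
$\chi$ is $o(1)$. Hence the line $\ker H(k)$ is $o(1)$-close either to
$\C\psi_1$ or to $\C\psi_2$.

This line depends continuously on $k$, and removing $Z_2$ does not disconnect the
chain. So the same alternative holds at $k_*$ and at $\tau k_*$. But
$\ker H(\tau k_*)=J\ker H(k_*)$ by \eqref{sym}, and $J$ exchanges $\psi_1$ and
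$\psi_2$. This contradiction shows that $Z_2=Z$.

A component of $\Sigma$ of dimension greater than $d-2$ would contain an
irreducible $Z$ of dimension $d-2$, contrary to \eqref{local}. Let $\Sigma'$ be
the union of $\{\ord\ge3\}$ and the components of $\Sigma$ of dimension less than
$d-2$. By \eqref{local}, $\dim\Sigma'\le d-3$. On $\Sigma\setminus\Sigma'$ we
have $2\le\dim\ker H\le\ord=2$. This proves (a).

At a stationary point, the Schur complement on the kernel vanishes together with
its first derivatives. Therefore $\ord(k)\ge2\dim\ker H(k)$. By (a), such a point
lies in $\Sigma'$. The real points of $\Sigma'$ form a real analytic set of
dimension at most $d-3$, which proves (b).

Finally, let $\lambda$ be a gap edge and let $k$ belong to the edge set. Along
any real line through $k$, the eigenvalues of $H$ that vanish at $k$ form
analytic branches. They cannot enter the gap, so their derivatives at $k$ are
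zero. These derivatives are the eigenvalues of the compression of the directional
derivative of $H$ to $\ker H(k)$. Thus $k$ is stationary, and (c) follows from
(b).
\end{proof}

\section{Discussion}

Part (a) of Theorem~\ref{main} locates the difference between Euclidean space and
the graphs of \cite{BK}. On those graphs the secular determinant vanishes to
second order on a set of co-dimension two, while the eigenfunction stays simple.
For a smooth real potential in dimension $d\ge4$, a second Bloch solution has to
appear along any such set.

The reality of $V$ is essential for (a). For $V=e^{i\gamma\cdot x}$ the matrix
$H(k)$ is triangular, and along the set $\{f_0=f_\gamma=\lambda\}$ it has a Jordan
block. Its kernel at a generic point of this set is one-dimensional.

Two questions are not settled here. We do not prove that edge sets are finite,
and we do not claim that the bound $d-3$ is attained. For $d=4$, the theorem
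leaves isolated points and curves as the only possibilities. We also prove
nothing for $d=3$. There the sphere $\mathbb S$ consists of two points, which
correspond to the two ends of a conic. Our argument does not exclude a Bloch
solution that concentrates on one wave at one end and on the other wave at the
other end.

\end{document}
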